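\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rth}{\mathbb{R}^3}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Curvature estimates for constant mean curvature disks\\ from an area bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the extrinsic curvature estimate of Meeks and Tinaglia for embedded disks of nonzero constant mean curvature in $\rth$. It rests on an a priori area bound and uses no Colding--Minicozzi theory.
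\end{abstract}

\section{Introduction.}

In this paper an \emph{$H$-surface} is a connected surface embedded in $\rth$ whose mean curvature, the average of the principal curvatures with respect to a unit normal $\xi$, is a constant $H>0$. An \emph{$H$-disk} is an $H$-surface with the topology of a closed disk.

Our purpose is to give a new proof of the following theorem of Meeks and Tinaglia~\cite{mt}.

\begin{theorem}[Extrinsic Curvature Estimate]\label{main}
For all $\delta,\cH>0$ there is a number $K_0(\delta,\cH)$ with the following property. If $\cD$ is an $H$-disk with $H\geq\cH$, and $p\in\cD$ satisfies $d_{\rth}(p,\partial\cD)\geq\delta$, then
\[
|A_\cD|(p)\leq K_0(\delta,\cH).
\]
\end{theorem}

Earlier curvature estimates require a further hypothesis, such as stability, small total curvature or bounded area; see \cite{cs,sc1,ss}. Theorem~\ref{main} requires none, and rescaled helicoids show that it has no analogue for $H=0$. The proof in \cite{mt} is the only one we know of. It finds a helicoid near a point of large curvature by the uniqueness theorem of Meeks and Rosenberg~\cite{mr}. It then carries the sheets of this helicoid out to a fixed scale, using stable minimal disks and an extension theorem of Colding and Minicozzi~\cite{cm}. A radius estimate, obtained from the dynamics theory of \cite{mt4}, deals with large $H$. None of these results is used here.

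The idea of our proof is that the area is bounded for free. Let $M$ be an $H$-surface of genus zero in the unit ball, and let $1/\mu$ be the radius of the largest ball tangent to $M$ on its mean convex side. Up to cutoff functions,
\begin{equation}\label{three}
\int_M\frac1\mu\leq C,\qquad
\Delta\log\mu\geq 2H\mu-|A|^2,\qquad
\int_M|A|^2\leq C\,\mathrm{Area}(M).
\end{equation}
By the first inequality, large area forces $\mu$ to be large on average. By the other two, the average of $H\mu$ is controlled by the average of $\log\mu$, so it cannot be large. Hence the area and the total curvature are bounded. A blow-up limit is then an embedded minimal surface of finite total curvature and zero flux, and such a surface is a plane. The radius estimate is proved separately, by sliding a sphere around a circle.

Each inequality in \eqref{three} has a precedent. The second comes from the two-point computations of Andrews~\cite{an}, Brendle~\cite{br1,br2} and Andrews and Li~\cite{al}. The third is Ilmanen's local Gauss--Bonnet estimate~\cite[Theorem~3]{il}. The closest work to ours is that of Niu~\cite{niu}. There the first inequality is combined with $\Delta\mu+|A|^2\mu\geq 2H\mu^2$, stability and H\"older's inequality to show, in all dimensions, that noncompact properly embedded constant mean curvature hypersurfaces of finite index are minimal. What is new here is that, once the inequality is written for $\log\mu$, the Gauss--Bonnet formula can take the place of stability and yields a uniform area bound. The reduction to planar domains with zero flux and the use of flux in the blow-up follow \cite{mt}. The radius estimate is a quantitative form of the plane separation argument of Meeks~\cite{me}.

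We prove all three inequalities below. Apart from textbook material, we quote only two classical results: the description of the ends of minimal surfaces of finite total curvature (Theorem~\ref{ftc}) and the height estimate for $H$-surfaces with planar boundary (Theorem~\ref{height}).

\section{Area and curvature estimates for planar domains.}\label{sec2}

The following conventions are in force from now on.
\begin{itemize}
\item $\B(p,r)$ is the open ball in $\rth$ with center $p$ and radius $r$, and $\B(r)=\B(\vec0,r)$.
\item On an $H$-surface, $A=-d\xi$ has eigenvalues $\lambda_1\geq\lambda_2$, and $K=\lambda_1\lambda_2$. With $x$ the position vector,
\[
\Delta x=2H\xi,\qquad \Delta\xi=-|A|^2\xi,\qquad |A|^2=4H^2-2K.
\]
\item Compact surfaces are smooth up to the boundary. This loses nothing in Theorem~\ref{main}, since $\cD$ can be exhausted by smooth subdisks.
\item An \emph{$H$-planar domain in the unit ball} is a compact $H$-surface $M\subset\ov\B(1)$ of genus zero with $\partial M=M\cap\partial\B(1)$.
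\item $C$ denotes an absolute constant, which may change from line to line.
\end{itemize}

\begin{definition}
The \emph{flux} of a closed curve $\gamma$ in an $H$-surface or in an oriented minimal surface is the vector $\int_\gamma(H\gamma+\xi)\times\dot\gamma$. The surface has \emph{zero flux} if this vector vanishes for every $\gamma$.
\end{definition}

The form $(Hx+\xi)\times dx$ is closed (see \cite{kks}), so every subdomain of an $H$-disk has zero flux. Rigid motions and homotheties preserve the property of having zero flux.

In this section we prove two theorems.

\begin{theorem}[Area Estimate]\label{area}
If $M$ is an $H$-planar domain in the unit ball and $H\leq1$, then
\[
\int_{M\cap\B(1/2)}\bigl(1+|A|^2\bigr)\leq\frac{C}{H^2}.
\]
\end{theorem}

\begin{theorem}\label{planar}
For each $h>0$ there is a number $K_1(h)$ such that $|A_M|(\vec0)\leq K_1(h)$ whenever $M$ is an $H$-planar domain in the unit ball with $h\leq H\leq1$, zero flux and $\vec0\in M$.
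\end{theorem}

\begin{remark}
The corresponding curvature estimate in \cite{mt} depends on the number of boundary components of $M$, which must then be bounded by a separate argument. That number plays no role here.
\end{remark}

The steps are as follows.
\begin{enumerate}
\item In Section~\ref{balls} we define $\mu$ and bound the integral of $1/\mu$.
\item In Section~\ref{diff} we prove the differential inequality for $\log\mu$.
\item In Section~\ref{gb} we apply the Gauss--Bonnet formula and deduce Theorem~\ref{area}.
\item In Section~\ref{blow} we obtain Theorem~\ref{planar} by rescaling.
\end{enumerate}

\subsection{Tangent balls on the mean convex side.}\label{balls}

Until the end of Section~\ref{gb}, $M$ is as in Theorem~\ref{area}. Since $\Int(M)$ is connected and properly embedded in $\B(1)$, it divides this ball into two components, and $\xi$ points everywhere into the same one. Call that component $X$.

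Our cutoff function is $\eta=1-|x|^2$. On $M$ we have $\Delta\eta=-4-4H\la x,\xi\ra$, and so
\begin{equation}\label{eta}
0\leq\eta\leq1,\qquad|\nabla\eta|\leq2,\qquad\Delta\eta\leq0.
\end{equation}
For distinct points $x,y\in M$ put
\[
Z(x,y)=\frac{2\la y-x,\xi(x)\ra}{|y-x|^2},
\]
and for $x\in\Int(M)$ define
\[
\mu(x)=\max\Bigl\{\frac4{\eta(x)},\ \sup_{y\in M\setminus\{x\}}Z(x,y)\Bigr\}\geq4.
\]

By Taylor's formula, for $y$ near $x$ the number $Z(x,y)$ differs by $O(|y-x|)$ from the normal curvature at $x$ in the direction of $y$, uniformly on the compact surface $M$. Therefore $\sup_yZ(x,y)$ is a bounded continuous function of $x$, it is at least $\lambda_1(x)$, and it is attained unless it equals $\lambda_1(x)$. In particular $\mu$ is continuous and $\eta\mu$ is bounded. Since $\lambda_1+\lambda_2>0$, we also have
\begin{equation}\label{lam}
|\lambda_2|\leq\lambda_1\leq\mu.
\end{equation}

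Let $B_x$ be the open ball of radius $1/\mu(x)$ centered at $x+\xi(x)/\mu(x)$. Its diameter is at most $\eta(x)/2<1-|x|$, so $\ov B_x\subset\B(1)$. A point $y\in M\setminus\{x\}$ lies in $B_x$ exactly when $Z(x,y)>\mu(x)$, and on $\partial B_x$ exactly when $Z(x,y)=\mu(x)$. Thus $B_x$ misses $M$, and so $B_x\subset X$.

\begin{lemma}\label{vol}
$\displaystyle\int_M\frac1\mu\leq4\pi$.
\end{lemma}

\begin{proof}
If $0<t<1/\mu(x)$, the closed ball of radius $t$ about $x+t\xi(x)$ lies in $B_x\cup\{x\}$. Hence $x$ is the unique point of $M$ nearest to $x+t\xi(x)$. The map $(x,t)\mapsto x+t\xi(x)$ is therefore injective on $\{0<t<1/\mu(x)\}$, with image in $\B(1)$. By \eqref{lam}, its Jacobian is $(1-t\lambda_1)(1-t\lambda_2)\geq(1-t\mu)^2$. Integration gives $\int_M1/(3\mu)\leq4\pi/3$.
\end{proof}

\subsection{The differential inequality for $\log\mu$.}\label{diff}

\begin{lemma}\label{pde}
In the sense of distributions on $\Int(M)$,
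\[
\Delta\log\mu\geq F:=2H\mu-|A|^2-\frac8\eta.
\]
\end{lemma}

\begin{proof}
It suffices to find, near each $p\in\Int(M)$, a smooth positive function $\psi$ with
\begin{equation}\label{support}
\psi\leq\mu,\qquad\psi(p)=\mu(p),\qquad\Delta\log\psi(p)\geq F(p).
\end{equation}
Indeed, given $\varepsilon>0$ and a small disk in $\Int(M)$, choose a smooth function $v$ on the disk with $F-\varepsilon<\Delta v<F$. By \eqref{support}, $\log\mu-v-w$ has no local maximum for any locally defined harmonic function $w$. So $\log\mu-v$ is subharmonic, and $\Delta\log\mu\geq F-\varepsilon$ as distributions.

By Section~\ref{balls}, one of the following three cases holds at $p$.

\medskip\noindent
\textbf{Case 1: $\mu(p)=4/\eta(p)$.}
Take $\psi=4/\eta$. By \eqref{eta}, $\Delta\log\psi=-\Delta\eta/\eta+|\nabla\eta|^2/\eta^2\geq0$, while $F(p)\leq0$ because $H\leq1$.

\medskip\noindent
\textbf{Case 2: $\mu(p)=\lambda_1(p)$.}
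Since $\mu\geq4>H$, the function $\kappa=\lambda_1-H=(\lambda_1-\lambda_2)/2$ is positive and smooth near $p$. The Hopf differential is holomorphic, which gives $\Delta\log\kappa=2K$. Take $\psi=\lambda_1=H+\kappa$. As $t\mapsto\log(H+e^t)$ is convex,
\[
\Delta\log\psi\geq\frac{\kappa}{\lambda_1}\,\Delta\log\kappa=(\lambda_1-\lambda_2)\lambda_2=2H\lambda_1-|A|^2.
\]

\medskip\noindent
\textbf{Case 3: $\mu(p)=Z(p,q)$ for some $q\neq p$.}
The ball $B_p\subset X$ is tangent to $M$ at $q\in\Int(M)$, so $\xi(q)$ points to its center. That is,
\[
\xi(q)=\xi(p)-\mu(p)(q-p).
\]
Let $R$ be the linear reflection in the plane $(q-p)^\perp$. The last formula says that $R\xi(p)=\xi(q)$, so $R$ maps $T_pM$ isometrically to $T_qM$. For $x\in M$ near $p$, set
\[
y(x)=\exp_q(R\exp_p^{-1}x),\qquad\ell=y(x)-x,\qquad f=2\la\ell,\xi\ra,\qquad g=|\ell|^2,
\]
and take $\psi=f/g=Z(x,y(x))$. The first two conditions in \eqref{support} are clear.

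Let $e_1,e_2$ be orthonormal principal directions at $p$, and put $a_i=\la q-p,e_i\ra$. All the following formulas are evaluated at $p$, where $f=\mu g$. The map $y$ sends the geodesic with initial velocity $e_i$ to the geodesic with initial velocity $Re_i$, so
\[
\partial_i\ell=Re_i-e_i=-\frac{2a_i}g\,\ell,\qquad
\Delta\ell=2H\bigl(\xi(q)-\xi(p)\bigr)=-2H\mu\,\ell.
\]
Using $\partial_i\xi=-\lambda_ie_i$ and $\Delta\xi=-|A|^2\xi$, we find
\begin{align*}
\partial_if&=-2(\mu+\lambda_i)a_i,&
\Delta f&=-(2H\mu+|A|^2)f+\frac8g\sum_i\lambda_ia_i^2,\\
\partial_ig&=-4a_i,&
\Delta g&=-4H\mu g+\frac8g\sum_ia_i^2.
\end{align*}
Consequently,
\[
\Delta\log f=-2H\mu-|A|^2-\frac4{g^2}\sum_i\Bigl(1+\frac{\lambda_i^2}{\mu^2}\Bigr)a_i^2,
\qquad
\Delta\log g=-4H\mu-\frac8{g^2}\sum_ia_i^2.
\]
Subtracting and using \eqref{lam},
\[
\Delta\log\psi=2H\mu-|A|^2+\frac4{g^2}\sum_i\Bigl(1-\frac{\lambda_i^2}{\mu^2}\Bigr)a_i^2\geq2H\mu-|A|^2.
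\]
This establishes \eqref{support} in every case.
\end{proof}

\subsection{Bounding the area and the total curvature.}\label{gb}

The next lemma is a weighted version of Ilmanen's estimate~\cite{il}. It is the only step in the proof of Theorem~\ref{area} that uses the genus of $M$.

\begin{lemma}\label{gauss}
$\displaystyle\int_M|A|^2\eta^8\leq C\int_M\eta^6$.
\end{lemma}

\begin{proof}
Let $s\in(0,1)$ be a regular value of $\eta|_M$, and let $M_s=M\cap\{\eta\geq s\}$. Suppose that $\partial M_s$ has $b$ components, and denote its curvature vector in $\rth$ by $\vec k$. Since $M_s$ has genus zero, $\chi(M_s)\geq-b$. By Fenchel's theorem, each component of $\partial M_s$ has total curvature at least $2\pi$. The Gauss--Bonnet formula then gives
\[
-\int_{M_s}K\leq\int_{\partial M_s}|\vec k|+2\pi b\leq2\int_{\partial M_s}|\vec k|.
\]

Write $\vec k=k_gn+\la AT,T\ra\xi$, where $T$ is the unit tangent and $n$ is a unit conormal of $\partial M_s$. As $|x|$ is constant on $\partial M_s$, we have $\la\vec k,x\ra=-1$ and $|\la n,x\ra|=|\nabla\eta|/2$. Hence $|k_g|\,|\nabla\eta|\leq2+2|A|$, and by \eqref{eta},
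\[
|\vec k|\leq|k_g|+|A|\leq\frac{2+4|A|}{|\nabla\eta|}.
\]
Insert this in the previous inequality, multiply by $8s^7$ and integrate over $s\in(0,1)$. By Sard's theorem and the coarea formula,
\[
-\int_MK\eta^8\leq32\int_M(1+2|A|)\eta^7.
\]
Since $|A|^2\leq4-2K$, it follows that
\[
\int_M|A|^2\eta^8\leq68\int_M\eta^6+128\int_M|A|\eta^7\leq\frac12\int_M|A|^2\eta^8+C\int_M\eta^6.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{area}]
Let $I=\int_M\mu\eta^8$, which is finite because $\eta\mu$ is bounded. For $s>0$, the function $\varphi=\max\{\eta-s,0\}^8$ is of class $C^2$ and has compact support in $\Int(M)$. By \eqref{eta}, it satisfies $\Delta\varphi\leq224\eta^6$. Test Lemma~\ref{pde} with $\varphi$, use $\log\mu>0$, and let $s\to0$ to get
\[
2HI\leq\int_M|A|^2\eta^8+8\int_M\eta^7+224\int_M\eta^6\log\mu.
\]
Now apply Lemma~\ref{gauss}, the inequalities $1\leq\log\mu\leq\mu^{1/2}$, H\"older's inequality and Lemma~\ref{vol}:
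\[
2HI\leq C\int_M\eta^6\mu^{1/2}=C\int_M(\mu\eta^8)^{3/4}\mu^{-1/4}\leq C\,(4\pi)^{1/4}I^{3/4}.
\]
Thus $I\leq CH^{-4}$. By the Cauchy--Schwarz inequality and Lemma~\ref{vol} again,
\[
\int_M\eta^4\leq(4\pi I)^{1/2}\leq CH^{-2}.
\]
Lemma~\ref{gauss} then gives $\int_M|A|^2\eta^8\leq CH^{-2}$. Since $\eta\geq3/4$ on $\B(1/2)$, the theorem follows.
\end{proof}

\subsection{From total curvature to pointwise curvature.}\label{blow}

We need the following classical description, for which see also \cite[Section~2]{hk}.

\begin{theorem}[Osserman \cite{os}, Jorge--Meeks \cite{jm}, Schoen \cite{sc2}]\label{ftc}
Let $\Sigma$ be a complete, connected, oriented minimal surface immersed in $\rth$ with $\int_\Sigma|A|^2<\infty$. Then the immersion is proper, and $\Sigma$ is conformally a closed Riemann surface with finitely many punctures. If $\Sigma$ is embedded then, after a rotation, its ends are graphs over the exterior of a disk in the $(x_1,x_2)$-plane of functions
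\[
u_j=\alpha_j\log r+\beta_j+v_j,\qquad|v_j|+r|\nabla v_j|=O(1/r),\qquad r=\sqrt{x_1^2+x_2^2}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{planar}]
Suppose that $M_n$ is a sequence of surfaces satisfying the hypotheses for one value of $h$, with $|A_{M_n}|(\vec0)\to\infty$. Let $p_n$ maximize $(\frac12-|x|)|A_{M_n}|(x)$ on $M_n\cap\ov\B(\frac12)$, and put
\[
c_n=|A_{M_n}|(p_n),\qquad r_n=\tfrac12\bigl(\tfrac12-|p_n|\bigr),\qquad
\Sigma_n=c_n\bigl((M_n\cap\ov\B(p_n,r_n))-p_n\bigr).
\]
Then $c_nr_n\to\infty$, so the boundaries of the $\Sigma_n$ leave every compact set and their mean curvatures tend to zero. Moreover $|A_{\Sigma_n}|\leq2$ and $|A_{\Sigma_n}|(\vec0)=1$. By Theorem~\ref{area} and scale invariance, $\int_{\Sigma_n}|A|^2\leq C/h^2$.

By the standard compactness theorem for pointed surfaces of bounded second fundamental form, a subsequence converges to a complete, connected, oriented minimal immersion $\phi\colon\Sigma\to\rth$. Convergence means that, on each compact domain of $\Sigma$, the map $\phi$ is a smooth limit of embeddings $\phi_n$ of that domain into $\Sigma_n$. Hence $\Sigma$ is not flat and has finite total curvature. It also has zero flux, because the flux of a closed curve $\gamma\subset\Sigma$ is the limit of the fluxes of the curves $\phi_n(\gamma)$.

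As the $\phi_n$ are embeddings, $\phi$ has no transverse self-intersections. Two minimal surfaces through a common point either coincide near that point or cross transversely at points arbitrarily close to it. Since $\phi$ is proper, it is therefore a finite covering of a properly embedded minimal surface $\Sigma'$. This surface is nonflat and has finite total curvature. Every closed curve in $\Sigma'$ has a multiple that lifts to a closed curve in $\Sigma$, so $\Sigma'$ has zero flux.

Apply Theorem~\ref{ftc} to $\Sigma'$. The flux of a loop around the $j$-th end is the integral of its unit conormal, and has third component $\pm2\pi\alpha_j$. Thus every $\alpha_j$ vanishes. Then $x_3$ is a bounded harmonic function on a finitely punctured closed Riemann surface, so it is constant. This makes $\Sigma'$ a plane, a contradiction.
\end{proof}

\section{The radius and curvature estimates for $H$-disks.}

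Theorem~\ref{planar} requires an upper bound for $H$. In this section we obtain one from a radius estimate, whose proof is independent of Section~\ref{sec2}, and then prove Theorem~\ref{main}.

\subsection{The radius estimate.}

We use the following well-known consequence of Alexandrov reflection and of Serrin's height bound for graphs~\cite{se}.

\begin{theorem}[Height Estimate \cite{me,kks}]\label{height}
Let $S$ be a compact $H$-surface contained in a closed half-space bounded by a plane $P$, with $\partial S=S\cap P\neq\emptyset$. Then every point of $S$ is within distance $2/H$ of $P$.
\end{theorem}

The next theorem is proved in \cite{mt} with an unspecified constant. The argument we give adapts the one in \cite{me}.

\begin{theorem}[Extrinsic Radius Estimate]\label{radius}
Every point $p$ of an $H$-disk $\cD$ satisfies $d_{\rth}(p,\partial\cD)\leq15/H$.
\end{theorem}

\begin{proof}
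We may assume that $H=1$ and $p=\vec0$. Suppose that $\partial\cD$ is disjoint from $\ov\B(15)$. We will find a subdisk of $\cD$ whose boundary links a thick solid torus, and then slide a ball around the torus.

Follow a path in $\cD$ from $\vec0$ until it first meets $\partial\B(10)$, at a point $q$. After a rotation, $q=(0,0,10)$. Choose a regular value $t\in(7,8)$ of $x_3|_\cD$. The component of $\cD\cap\{x_3\geq t\}$ containing $q$ must meet $\partial\cD$, since otherwise it would violate Theorem~\ref{height}. For the same reason, if $t'\in(2,3)$ is a regular value, the component of $\cD\cap\{x_3\leq t'\}$ containing $\vec0$ meets $\partial\cD$. Hence one component of the relatively open set
\[
U=\cD\cap\bigl(\{x_3<3\}\cup\B(11)\cup\{x_3>7\}\bigr)
\]
contains both a point of $\partial\cD\cap\{x_3<3\}$ and a point of $\partial\cD\cap\{x_3>7\}$. Join these two points by a simple arc $\sigma\subset U$ whose interior lies in $\Int(\cD)$. The arc cuts $\cD$ into two closed disks; let $E$ be one of them.

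Consider the circle $\Gamma=\{x_1^2+x_2^2=144,\ x_3=5\}\subset\partial\B(13)$, and let $T$ be the open solid torus of points at distance less than $2$ from $\Gamma$. Then
\[
T\subset\{3<x_3<7\}\cap\{11<|x|<15\},
\]
so $T$ is disjoint from $\partial E\subset\sigma\cup\partial\cD$. The flat disk bounded by $\Gamma$ misses $\partial\cD$, and it contains every point at which $\sigma$ meets the plane $\{x_3=5\}$. The endpoints of $\sigma$ lie on opposite sides of this plane, so $\partial E$ and $\Gamma$ have linking number $\pm1$. Equivalently, $\Gamma$ has algebraic intersection number $\pm1$ with $E$.

Let $\wt T$ be the universal cover of $T$ with its flat metric, and let $\wt E\subset\wt T$ be the preimage of $E\cap T$. This is a properly embedded surface without boundary, cooriented by $\xi$. Since $\wt T$ is simply connected, counting signed crossings from a base point defines a locally constant function
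\[
N\colon\wt T\setminus\wt E\to\mathbb Z
\]
that increases by $1$ whenever $\wt E$ is crossed in the direction of $\xi$. This function is bounded on compact subsets of $\wt T$. By the previous paragraph, one of the two generators of the deck group increases $N$ by $1$.

Parameterize the lift of $\Gamma$ by the angle $\theta\in\R$, increasing in the direction of that generator. Let $B(\theta)\subset\wt T$ be the closed ball of radius $3/2$ centered at the point with parameter $\theta$, and let $W$ be the closure of $\{N\leq0\}$. Then $B(\theta)$ misses $W$ for all large $\theta$, and it lies in $W$ for all large $-\theta$. So there is a largest $\theta_0$ for which $B(\theta_0)$ meets $W$, and the interior of $B(\theta_0)$ is disjoint from $W$.

A point $z\in B(\theta_0)\cap W$ lies on $\partial W\subset\wt E$, and the values of $N$ on the two sides of $\wt E$ near $z$ are $0$ and $1$. Thus $B(\theta_0)$ is tangent to $\wt E$ at $z$ and lies locally on the side to which $\xi$ points. Both principal curvatures at $z$ are then at most $2/3$, which contradicts $H=1$.
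\end{proof}

\subsection{The curvature estimate.}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\cD$ and $p$ be as in the statement. By Theorem~\ref{radius}, $H\delta\leq15$. Choose $r\in[\delta/30,\delta/15]$ so that $\partial\B(p,r)$ is transverse to $\cD$, and let $M$ be the component of $\cD\cap\ov\B(p,r)$ containing $p$. As a subdomain of $\cD$, the surface $M$ has genus zero and zero flux. So $\frac1r(M-p)$ is an $(rH)$-planar domain in the unit ball which has zero flux and contains $\vec0$, and
\[
\frac{\delta\cH}{30}\leq rH\leq1.
\]
Theorem~\ref{planar} now gives
\[
|A_\cD|(p)\leq\frac1r\,K_1\Bigl(\frac{\delta\cH}{30}\Bigr)\leq\frac{30}\delta\,K_1\Bigl(\frac{\delta\cH}{30}\Bigr)=:K_0(\delta,\cH).\qedhere
\]
\end{proof}

\end{document}
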